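# Finn's starting problem in the plane, and the exact rate of convergence in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid body in a viscous incompressible fluid starts from rest and reaches a small constant velocity. We prove that the flow converges to the steady flow past the body in every dimension $n\ge2$. The case $n=2$ was open. For $\frac{n+1}{n-1}<q\le\infty$, the $L^q$ distance to the steady flow is bounded above and below by multiples of $t^{-\frac{n-1}{2}+\frac{n+1}{2q}}$. For $n\ge3$ this improves the best known exponent by the factor $\frac{n+1}{n}$, and we also identify the leading term.

## 1. Introduction

Let $D\subset\mathbb R^n$, $n\ge2$, be a connected exterior domain with nonempty compact $C^2$ boundary, and let $\mathcal O=\mathbb R^n\setminus D$. Let $a>0$ and
$$\psi\in C^1(\mathbb R),\qquad|\psi|\le1,\qquad\psi=0\text{ on }(-\infty,0],\qquad\psi=1\text{ on }[1,\infty).\tag{1.1}$$
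The flow produced by moving $\mathcal O$ with velocity $-a\psi(t)e_1$ solves
$$\begin{gathered}\partial_tu+u\cdot\nabla u=\Delta u-a\psi\,\partial_1u-\nabla p,\qquad\operatorname{div}u=0\quad\text{in }D,\\ u|_{\partial D}=-a\psi e_1,\qquad u\to0\ \ (|x|\to\infty),\qquad u|_{t=0}=0.\end{gathered}\tag{1.2}$$
Finn's starting problem [Fi] asks whether, for small $a$, $u(t)$ converges to a solution of
$$u_s\cdot\nabla u_s=\Delta u_s-a\partial_1u_s-\nabla p_s,\quad\operatorname{div}u_s=0,\quad u_s|_{\partial D}=-ae_1,\quad u_s\to0\ \ (|x|\to\infty).\tag{1.3}$$
Put
$$q_*=\frac{n+1}{n-1},\qquad\gamma_q=\frac{n-1}2-\frac{n+1}{2q}.$$

### Previous results

After a partial answer by Heywood [He], the problem was solved for $n=3$ by Galdi, Heywood and Shibata [GHS]. Takahashi [T1] treated all $n\ge3$. Assuming that $(1+\max|\psi'|)a^{(n-2)/(n+1)}$ is small, he proved
$$\|u(t)-u_s\|_q=O\big(t^{-\frac n{n+1}\gamma_q+\varepsilon}\big),\qquad n\le q\le\infty,\tag{1.4}$$
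and suggested that this is sharp. To our knowledge it is the best known rate. The weighted estimates of [T2] for $n=3$ have the same underlying exponent. Hishida and Maremonti [HM] and Palma [P] allow large initial velocities for $n=3$, with slower rates ($t^{-1/2}$ in $L^\infty$).

For $n=2$ and small $a$, Finn and Smith [FS] constructed a steady flow. Korobkov and Ren [KR] proved that it is the only solution with finite Dirichlet integral. Maekawa [M2] proved its stability under small, well-localized perturbations. In the starting problem the perturbation is essentially $-u_s$, which is not even in $L^3$. The planar starting problem is listed as open in [P, §1.1].

### New results

Define
$$d(x,t)=|x-ate_1|+\sqrt t\quad(t\ge0),\qquad\rho(x,t)=\inf_{\tau\ge\max(t,0)}d(x,\tau)\quad(t\in\mathbb R),$$
$$W(x,t)=(1+a\rho(x,t))^{1-n},\qquad\omega(x)=1+(a+a|x|)^{-1/4},\qquad w=\omega W.$$
The function $W(x,0)$ is comparable to the classical wake weight $[(1+a|x|)(1+a|x|-ax_1)]^{-(n-1)/2}$. Let
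$$\eta=a^{1/4}\quad(n\ge3),\qquad\eta=1/|\log a|\quad(n=2).$$

**Theorem 1 (attainability).** *Let $n\ge2$. There are $a_0,C>0$, depending only on $D$, such that the following holds for $0<a\le a_0$. Problem (1.3) has a solution with $\nabla u_s\in L^2(D)$ and $|u_s(x)|\le Ca\eta\,w(x,0)$. For every $\psi$ satisfying (1.1), problem (1.2) has a unique global mild solution $u$, and*
$$|u(x,t)-u_s(x)|\le Ca\eta\,w(x,t)\qquad(x\in D,\ t\ge2).\tag{1.5}$$
*In particular $u(t)-u_s=O(t^{1-n})$ uniformly on bounded sets.*

Mild solutions are defined in Section 2. Let $\Gamma$ be the fundamental solution of the time-dependent Oseen system. Let $\mathbf F=\int_{\partial D}(\partial_\nu u_s-p_s\nu)\,dS$ be the force exerted by the body on the steady flow, where $\nu$ is the outer normal of $D$.

**Theorem 2 (exact rate).** *In the setting of Theorem 1, let $q_*<q\le\infty$. There are $c_1,c_2>0$, depending on $D,a,\psi,q$, such that for all large $t$*
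$$c_1t^{-\gamma_q}\le\|u(t)-u_s\|_q\le c_2t^{-\gamma_q}.\tag{1.6}$$
*For $1\le q\le q_*$ and large $t$, $u(t)-u_s\notin L^q(D)$. Moreover $\mathbf F_1<0$, and if $n\ge3$ and $q_*<q\le\infty$, then*
$$\Big\|u(t)-u_s+\int_t^\infty\Gamma(\cdot,\sigma)\mathbf F\,d\sigma\Big\|_q=o(t^{-\gamma_q}).\tag{1.7}$$

| Case | Previously | Here |
|---|---|---|
| $n=2$, $L^\infty$ | convergence unknown | exactly $t^{-1/2}$ |
| $n=3$, $L^3$ | $O(t^{-1/4+\varepsilon})$ | exactly $t^{-1/3}$ |
| $n=3$, $L^\infty$ | $O(t^{-3/4+\varepsilon})$ | exactly $t^{-1}$ |

Thus (1.4) is not sharp. Our smallness condition also does not involve $\psi'$. Where [T1] applies, its solution coincides with ours by the usual uniqueness of mild solutions in Kato's class. For $n=2$ and smooth boundary, [KR] identifies $u_s$ with the Finn–Smith solution. Neither identification is used below.

### Method

The $L^q$–$L^r$ estimates behind (1.4) do not see the drift $a\partial_1$. We use instead the weight $\rho(x,t)$, which measures the distance to the part of the wake that has not yet formed. It satisfies a triangle inequality, and this makes the nonlinear estimate close even for $n=2$, where it is critical. The boundary is handled by a local decay estimate that is uniform in $a$.

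Combining local decay with a cut-off goes back to Iwashita [I] and Kobayashi–Shibata [KS]. Earlier local decay estimates are in [KS, ES] for $n\ge3$ and in [DS, Hi, M1] for $n=2$. We prove the version we need. Pointwise potential estimates for nonstationary flow past a three-dimensional body appear in [Mi, De]. The lower bound uses two classical ideas (see [FS, G]): the energy equality forces nonzero drag, and in the plane the transverse velocity decays faster than the longitudinal one.

## 2. Preliminaries

Throughout, $0<a\le1/2$. In Sections 2–5, the constants in $\lesssim$ and $\approx$ do not depend on $a$ or $\psi$. We write $x=(x_1,x')$ and $(\operatorname{div}F)_i=\sum_j\partial_jF_{ij}$, and $\langle\cdot,\cdot\rangle$ is the integral pairing over $D$. Fix $L\ge1$ with $\mathcal O\subset B_L$, and set
$$\Omega=D\cap B_{3L},\qquad\mathcal A=B_{2L}\setminus\overline{B_L}.$$
We use four standard facts.

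**(F1) The semigroup.** Let $1<r<\infty$, and let $P$ be the Helmholtz projection onto $L^r_\sigma=\{v\in L^r(D):\operatorname{div}v=0,\ v\cdot\nu=0\}$. The Stokes operator with domain $\mathcal D_r=W^{2,r}\cap W_0^{1,r}\cap L^r_\sigma$ generates an analytic semigroup [FaS]. Hence so does its lower-order perturbation $A_a=P(-\Delta+a\partial_1)$, whose adjoint is $A_{-a}$. We have
$$\|e^{-tA_{\pm a}}f\|_{W^{j,r}}\lesssim t^{-j/2}\|f\|_r\qquad(j=0,1,2,\ \ 0<t\le1).$$
Write $T(t)=e^{-tA_a}$. Duality and the Gagliardo–Nirenberg inequality give, for $n<r<\infty$, $r\le q\le\infty$ and $0<t\le1$,
$$\|T(t)P(f+\operatorname{div}F)\|_q\lesssim t^{-\frac12-\frac n2(\frac1r-\frac1q)}(\|f\|_r+\|F\|_r).\tag{2.1}$$

**(F2) Local regularity** [G, Ch. IV]. Let $L\le R<R'$. If $-\Delta v+\nabla p=g$ and $\operatorname{div}v=0$ weakly in $D\cap B_{R'}$, and $v=0$ on $\partial D$, then
$$\|v\|_{W^{2,r}(D\cap B_R)}\lesssim\|g\|_{L^r(D\cap B_{R'})}+\|v\|_{W^{1,r}(D\cap B_{R'})}.$$

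**(F3) The Oseen tensor.** Let $\mathbb P$ be the projection on $\mathbb R^n$ with symbol $\mathbb P(\xi)=I-\xi\otimes\xi/|\xi|^2$. Then $\hat\Gamma(\xi,t)=e^{-t(|\xi|^2+ia\xi_1)}\mathbb P(\xi)$ and $|\nabla^j\Gamma(x,t)|\lesssim d(x,t)^{-n-j}$. For $x\ne0$ this includes $t=0$, where $\Gamma$ is the kernel of $\mathbb P$.

**(F4) A solenoidal cut-off.** Take $\chi\in C_c^\infty(B_{2L})$ equal to $1$ near $\overline{B_L}$. For $z$ solenoidal in $B_{2L}$, put $\Pi z=\chi z-\operatorname{Bog}(\nabla\chi\cdot z)$, where $\operatorname{Bog}$ is the Bogovskiĭ operator of $\mathcal A$ [G, §III.3]. Then $\Pi z$ is solenoidal, is supported in $\overline{B_{2L}}$, and equals $z$ on $B_L$. Since $\operatorname{Bog}$ gains one derivative in every $L^r$, the operator $\Pi$ is bounded in all $W^{k,r}$ and $C^k$ norms.

Considering the cases $a\sigma\le|x|/2$ and $a\sigma>|x|/2$ gives
$$d(x,\sigma)\ge\tfrac12\min\{|x|,(|x|/a)^{1/2}\}.\tag{2.2}$$
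Since $d$ is 1-Lipschitz in $x$, it follows that
$$d(x-y,\sigma)\approx d(x,\sigma)\gtrsim1\qquad\text{if }|y|\le3L\text{ and }|x|\ge|y|+L.\tag{2.3}$$

### Mild solutions

Let $n<r<\infty$, and let $f,F\in L^\infty_{\rm loc}(\mathbb R;L^r(D))$ vanish for large negative times. Set
$$\mathcal S[f,F](t)=\int_{-\infty}^tT(t-\tau)P(f+\operatorname{div}F)(\tau)\,d\tau,\qquad\mathcal BF=\mathcal S[0,F].$$
By duality, $v=\mathcal S[f,F]$ is the only function in $C(\mathbb R;L^r_\sigma)$ that vanishes for large negative times and satisfies
$$\tfrac d{dt}\langle v,\zeta\rangle=\langle v,(\Delta+a\partial_1)\zeta\rangle+\langle f,\zeta\rangle-\langle F,\nabla\zeta\rangle\qquad(\zeta\in\mathcal D_{r'}).\tag{2.4}$$

Fix a solenoidal $b\in C_c^\infty(B_L)$ equal to $e_1$ near $\mathcal O$. Put $f_0=-\Delta b+a\partial_1b$ and
$$U=-a\psi b+a\,\mathcal S[\psi'b+\psi f_0,0],\qquad G(u)=-u\otimes u+a(1-\psi)\,u\otimes e_1.$$
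A *mild solution* of (1.2) is a function $u\in C(\mathbb R;L^{4n}(D))$, zero for $t\le0$, such that
$$u=U+\mathcal BG(u).\tag{2.5}$$
This is Duhamel's formula for $u+a\psi b$. Mild solutions are unique by (2.1) and the singular Gronwall inequality.

### The far field

Define
$$\mathcal Ig(x,t)=\int_{-\infty}^t\int_{\mathbb R^n}d(x-y,t-\tau)^{-n-1}g(y,\tau)\,dy\,d\tau,$$
$$\mathcal Cz=\Pi(\Delta+a\partial_1)z-(\Delta+a\partial_1)\Pi z.$$

**Lemma 2.1.** *Let $v=\mathcal S[f,F]$ with $r=2n$ and with $f(t)$ supported in $\overline{B_L}$. For $|x|>3L$ and $e\in\mathbb R^n$, put $z_\sigma(y)=\Gamma(x-y,\sigma)e$. Then*
$$v(x,t)\cdot e=\langle v(t),\Pi z_0\rangle+\int_0^\infty\Big(\langle v(t-\sigma),\mathcal Cz_\sigma\rangle+\langle F(t-\sigma),\nabla\Pi z_\sigma-\nabla z_\sigma\rangle\Big)d\sigma.\tag{2.6}$$
*Consequently,*
$$\begin{aligned}|v(x,t)|\lesssim{}&|x|^{-n}\|v(t)\|_{L^1(\Omega)}+\mathcal I|F|(x,t)\\&+\int_{-\infty}^td(x,t-\tau)^{-n}\Big(\inf_{c\in\mathbb R^n}\|v(\tau)-c\|_{L^1(\mathcal A)}+\|F(\tau)\|_{L^1(\Omega)}\Big)d\tau.\end{aligned}\tag{2.7}$$

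*Proof.* Let $g\in C_c^\infty(\{|x|>3L\})$ and $z(y,\tau)=\int\Gamma(x-y,t-\tau)g(x)\,dx$. Then $z$ is solenoidal, $(\partial_\tau+\Delta+a\partial_1)z=0$, and $z(t)=\mathbb Pg$.

The field $\zeta=z-\Pi z$ vanishes on $B_L$, is $C^1$ in $\tau$ with values in $\mathcal D_{r'}$, and satisfies $(\partial_\tau+\Delta+a\partial_1)\zeta=\mathcal Cz$. Insert it in (2.4) and integrate in time. Since $\langle f,\zeta\rangle=0$ and $\langle v(t),\mathbb Pg\rangle=\langle v(t),g\rangle$, we obtain (2.6) tested against $g$.

The field $\mathcal Cz_\sigma$ is solenoidal and supported in $\overline{\mathcal A}$, so its integral is zero. We may therefore subtract any constant from $v$ in that term. Now (2.7) follows from (F3), (F4) and (2.3). ∎

## 3. The weights

Write $\rho(x)=\rho(x,0)$ and $V(t)=(1+a^2t_+)^{1-n}$, so that $V(t)\approx W(0,t)$. Since $d$ is subadditive in $(x,t)$,
$$\rho(x,t)\le d(x-y,t-\tau)+\rho(y,\tau)\qquad(\tau\le t).\tag{3.1}$$
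From the definition and (2.2),
$$\rho(x)\gtrsim|x'|+(x_1)_-+\min\{|x|,(|x|/a)^{1/2}\},\qquad\rho(x,t)\ge\max\{\rho(x),\sqrt{t_+}\}.\tag{3.2}$$
In particular $|\{\rho\le R\}|\lesssim aR^{n+1}$ for $aR\ge1$. Hence, for $t\ge1$ and $\alpha q>n+1$,
$$\|(\rho+\sqrt t)^{-\alpha}\|_q\le C_a\,t^{-\frac\alpha2+\frac{n+1}{2q}}.\tag{3.3}$$
So for $q>q_*$ we have $w(\cdot,0)\in L^q$ and $\|w(\cdot,t)\|_q=O(t^{-\gamma_q})$. Note that $q_*\le3<2n$.

Next,
$$W(x,t)\approx V(t)\quad(|x|\le5L),\qquad W(x,0)W(x,t)\lesssim V(t)\quad(x\in\mathbb R^n).\tag{3.4}$$
The first relation holds because $\rho$ is 1-Lipschitz in $x$. For the second, let $t>0$. If $|x|\le at/2$, then $\rho(x,t)\ge at/2$. Otherwise $(1+a\rho(x))^2\gtrsim1+a|x|\gtrsim1+a^2t$.

Finally, the set $\{\sigma:d(x,\sigma)\le R\}$ has measure at most $\min(R^2,2R/a)$. Dyadic summation gives
$$\int_{\{d(x,\sigma)\ge R\}}d(x,\sigma)^{-\alpha}d\sigma\lesssim\frac1{1+aR}\times\begin{cases}R^{2-\alpha},&\alpha>2,\\1+(aR)^{-1/4},&\alpha=2.\end{cases}\tag{3.5}$$

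**Lemma 3.1.**

*(a) $\mathcal I\big(w(\cdot,0)\,w\big)\lesssim a^{-1}W$.*

*(b) If $I\subset(-\infty,1]$ is a time interval of length $1$, then $\mathcal I\big(1_IW(\cdot,0)\big)\lesssim W$.*

*(c) For $|x|\ge1$ we have $|x|^{-n}V(t)\lesssim a^{1/4}w(x,t)$, and*
$$\int_{-\infty}^td(x,t-\tau)^{-n}V(\tau)\,d\tau\lesssim\begin{cases}a^{1/4}w(x,t),&n\ge3,\\w(x,t),&n=2.\end{cases}$$

*(d) If $n=2$ and the integral in (c) is restricted to an interval $I$ of length $1/a$, it is $\lesssim a^{1/8}w(x,t)$.*

*Proof.* Fix $(x,t)$. Put $R=\rho(x,t)$ and
$$E=\{(y,\tau):\tau\le t,\ 1+a\rho(y,\tau)\ge\tfrac12(1+aR)\}.$$
On $E$ we have $W(y,\tau)\lesssim W(x,t)$. At any point outside $E$, (3.1) gives
$$aR>1,\qquad\rho(y)<R/2,\qquad d(x-y,t-\tau)>R/2.\tag{3.6}$$

(a) Rescale $(x,t)\mapsto(ax,a^2t)$, which produces the factor $a^{-1}$. It then suffices to treat $a=1$ with $\omega(y)=1+|y|^{-1/4}$. By (3.5),
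$$k_0(x):=\int_0^\infty d(x,\sigma)^{-n-1}d\sigma\lesssim\rho(x)^{1-n}(1+\rho(x))^{-1}.$$
The contribution of $E$ is $\lesssim W(x,t)$ provided that
$$\sup_x\int k_0(x-y)\,\omega(y)^2\,W(y,0)\,dy<\infty.\tag{3.7}$$

Where $\min(|y|,|x-y|)\le1$, the integrand is $\lesssim(1+|x-y|^{1-n})(1+|y|^{-1/2})$, and this part of the integral is uniformly bounded. For the rest, put $\alpha(s)=1+s_-+\sqrt{s_+}$. By (3.2), $1+\rho(y)\gtrsim|y'|+\alpha(y_1)$. The remaining part is therefore at most a constant times
$$\int\big(|x'-y'|+\alpha(x_1-y_1)\big)^{-n}\alpha(y_1)^{-1}dy\lesssim\int_{\mathbb R}\frac{ds}{\alpha(x_1-s)\,\alpha(s)}.$$
Now $1/\alpha\le g_1+2g_2$, where $g_1=s^{-1/2}1_{s>1}$ and $g_2=(1+|s|)^{-1}$. We have $g_1*g_1\le\pi$, $g_1\in L^3$ and $g_2\in L^{3/2}\cap L^2$. This proves (3.7).

Outside $E$, use $w(y,\tau)\le w(y,0)$ and integrate first in $\tau$. By (3.5) and (3.6) the contribution is
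$$\lesssim R^{-n}\int_{\rho\le R}w(y,0)^2dy\lesssim R^{-n}\sum_{1\le2^j\le2R}2^{j(n+1)}2^{-2j(n-1)}\lesssim R^{1-n}\lesssim W(x,t).$$

(b) For $\tau\le1$ we have $W(y,0)\approx W(y,\tau)$, by (3.1). Also $\int d(y,\sigma)^{-n-1}dy=C\sigma^{-1/2}$. So $E$ contributes $\lesssim W(x,t)$. Its complement contributes
$$\lesssim R^{-n-1}\int_{\rho\le R}W(y,0)\,dy\lesssim R^{-n-1}a^{-n}(aR)^2=a(aR)^{1-n}\lesssim W(x,t).$$

(c) For $|x|\ge1$ we have $\rho(x)\gtrsim\min(|x|,1/a)\ge1$, and hence
$$\rho(x)^{-1/4}\lesssim a^{1/4}\omega(x).\tag{3.8}$$
The first claim follows from $V(t)\lesssim(1+a|x|)^{n-1}W(x,t)$ and $|x|^{-1}\lesssim a^{1/4}\omega(x)$.

The times with $(0,\tau)\in E$ contribute $\lesssim W(x,t)\int_0^\infty d(x,\sigma)^{-n}d\sigma$. By (3.5) and (3.8), this last integral is $\lesssim a^{1/4}\omega(x)$ if $n\ge3$, and $\lesssim\omega(x)$ if $n=2$. By (3.5) and (3.6), the other times contribute $\lesssim R^{2-n}/(aR)\lesssim a^{n-2}W(x,t)$.

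(d) Write $d=d(x,t-\tau)$. By (3.1), $V(\tau)\lesssim(1+ad)W(x,t)$. Since $d\ge\max(\rho(x),\sqrt{t-\tau})$,
$$\int_{I\cap(-\infty,t)}(d^{-2}+ad^{-1})\,d\tau\le\int_0^{1/a}\big(\rho(x)^{-1/4}\sigma^{-7/8}+a\sigma^{-1/2}\big)d\sigma\lesssim a^{1/8}\omega(x).\qquad∎$$

## 4. Local decay, uniformly in $a$

Put $\mu(t)=(\sqrt t+at)^{-n}$. Put $\ell(t)=1$ if $n\ge3$, and $\ell(t)=\log(2+\min(t,a^{-2}))$ if $n=2$. Let
$$m(t)=t^{-1+\frac1{8n}}\quad(0<t<1),\qquad m(t)=\mu(t)\,\ell(t)^{-2}\quad(t\ge1).$$
Integrating separately below and above $a^{-2}$ gives the first inequality in
$$\int_t^\infty m(\sigma)\,d\sigma\lesssim\frac{V(t)}{\ell(t)}\quad(t\ge0),\qquad\int_0^\infty m(\sigma)V(t-\sigma)\,d\sigma\lesssim V(t)\quad(t\in\mathbb R).\tag{4.1}$$
The second follows from the first by splitting at $\sigma=t_+/2$.

**Proposition 4.1.** *If $f,F\in L^{2n}(D)$ vanish outside $\Omega$, then*
$$\|\partial_t^jT(t)P(f+\operatorname{div}F)\|_{L^\infty(D\cap B_{4L})}\lesssim m(t)\,(\|f\|_{2n}+\|F\|_{2n})$$
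*for $j=0$, $t>0$, and for $j=1$, $t\ge1$.*

*Proof.* For $t<1$ this follows from (2.1). For $t\ge1$ we study the resolvent.

**Step 1: localized resolvents.** Let $B=B_{5L}$. Let $H$ and $Y$ be the spaces of complex solenoidal fields in $H^1(\mathbb R^n)$ and $H^1(B)$, respectively. Let $H_0=\{z\in H:z=0\text{ on }\mathcal O\}$. Functionals in $Y'$ act on $H$ by restriction. For $\operatorname{Re}\lambda>0$ put
$$\mathfrak a_\lambda(u,z)=\int_{\mathbb R^n}\big(\lambda u\cdot z+\nabla u:\nabla z+a\,\partial_1u\cdot z\big).$$
Then $\operatorname{Re}\mathfrak a_\lambda(u,\bar u)=\operatorname{Re}\lambda\,\|u\|_2^2+\|\nabla u\|_2^2$.

For $\varphi\in Y'$, the Lax–Milgram lemma gives $u^\varphi\in H$ with $\mathfrak a_\lambda(u^\varphi,\cdot)=\varphi$ on $H$, and $u_D^\varphi\in H_0$ with $\mathfrak a_\lambda(u_D^\varphi,\cdot)=\varphi$ on $H_0$. Define
$$\mathcal R_0(\lambda)\varphi=u^\varphi|_B,\qquad\mathcal R(\lambda)\varphi=u_D^\varphi|_B.$$
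Poincaré's inequality gives $\|z\|_Y\lesssim\|\nabla z\|_2$ on $H_0$. Hence $\|\mathcal R(\lambda)\|_{Y'\to Y}\lesssim1$.

For $|\lambda|\ge1$, the real and imaginary parts of the energy identity give $|\lambda|\|u\|_2^2+\|\nabla u\|_2^2\lesssim|\mathfrak a_\lambda(u,\bar u)|$. So the exterior resolvent has norm $\lesssim|\lambda|^{-1}$ on $L^2_\sigma$. It has norm $\lesssim|\lambda|^{-1/2}$ from $H_0'$ to $L^2_\sigma$ and from $L^2_\sigma$ to $H_0$. Its $k$-th derivative is a multiple of its $(k+1)$-th power, so
$$\|\mathcal R^{(k)}(\lambda)\|\lesssim|\lambda|^{-k}\qquad(|\lambda|\ge1).\tag{4.2}$$

**Step 2: a formula for the derivatives.** For $g\in Y$, let $g^\lambda$ be the unique element of $H$ that equals $g$ on $\mathcal O$ and satisfies $\mathfrak a_\lambda(g^\lambda,\cdot)=0$ on $H_0$. Explicitly, $g^\lambda=\Pi g-u_D^\varphi$ with $\varphi=\mathfrak a_\lambda(\Pi g,\cdot)$. Define $\mathcal N(\lambda):Y\to Y'$ and $\mathcal Q,\tilde{\mathcal Q}$ by
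$$(\mathcal Ng)(z)=\mathfrak a_\lambda(g^\lambda,\Pi z),\qquad\mathcal Q=I-\mathcal R_0\mathcal N,\qquad\tilde{\mathcal Q}=I-\mathcal N\mathcal R_0.$$

For $z\in H$ we have $z-\Pi z\in H_0$. Therefore $\mathcal R_0\mathcal Ng=g^\lambda|_B$. If $g=\mathcal R_0\varphi$, then $g^\lambda=u^\varphi-u_D^\varphi$. This yields the Krein-type formula
$$\mathcal R=\mathcal R_0-\mathcal R_0\mathcal N\mathcal R_0=\mathcal Q\mathcal R_0=\mathcal R_0\tilde{\mathcal Q},\tag{4.3}$$
and also
$$(\mathcal N\mathcal R_0\varphi)(z)=\varphi(\Pi z)-\mathfrak a_\lambda(u_D^\varphi,\Pi z).\tag{4.4}$$
These formulas and the bound for $\mathcal R$ show that
$$\|\mathcal N\|+\|\mathcal Q\|+\|\tilde{\mathcal Q}\|\lesssim1\qquad(|\lambda|\le1).\tag{4.5}$$

Since $\mathcal Ng$ depends only on $g|_{\mathcal O}$, we have $\mathcal N(\lambda)\mathcal R_0(\lambda')\mathcal N(\lambda')=\mathcal N(\lambda)$. The functional $\varphi=\mathcal N(\lambda')g$ annihilates all fields vanishing on $\mathcal O$. Thus $u_D^\varphi=0$, and (4.4) gives $\mathcal N(\lambda)\mathcal R_0(\lambda)\mathcal N(\lambda')=\mathcal N(\lambda')$. Subtracting these identities and letting $\lambda'\to\lambda$ gives $\mathcal N'=-\mathcal N\mathcal R_0'\mathcal N$. It follows that
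$$\mathcal R'=\mathcal Q\mathcal R_0'\tilde{\mathcal Q},\qquad\mathcal Q'=-\mathcal Q\mathcal R_0'\mathcal N,\qquad\tilde{\mathcal Q}'=-\mathcal N\mathcal R_0'\tilde{\mathcal Q}.$$
Hence for $k\ge1$, $\mathcal R^{(k)}$ is a linear combination of the products
$$\mathcal Q\,\mathcal R_0^{(k_1)}\mathcal N\,\mathcal R_0^{(k_2)}\cdots\mathcal N\,\mathcal R_0^{(k_i)}\tilde{\mathcal Q},\qquad k_1,\dots,k_i\ge1,\quad k_1+\dots+k_i=k.\tag{4.6}$$

**Step 3: the whole-space resolvent.** Let $|\lambda|\le1$, and put
$$\theta=2+1/|\lambda|,\qquad M_k=\int_1^\theta t^k\mu(t)\,dt\gtrsim1.$$
Extend $\varphi\in Y'$ to $H^1(B)$ with the same norm, and regard it as an element of $H^{-1}(\mathbb R^n)$. Then $\mathcal R_0=\int_0^\infty e^{-\lambda t}K(t)\,dt$, where $K(t)\varphi=(\Gamma(t)*\varphi)|_B$.

Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. The contribution of $(1-\beta)K$ is bounded together with all its $\lambda$-derivatives, because $\int_0^2e^{-t|\xi|^2}dt\lesssim(1+|\xi|^2)^{-1}$.

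For $t\ge1$ and $|x|\le10L$ we have $d(x,t)\approx\sqrt t+at$. Since $\partial_t\Gamma=(\Delta-a\partial_1)\Gamma$, (F3) gives
$$|\partial_t^j\nabla^i\Gamma(x,t)|\lesssim t^{-j}(\sqrt t+at)^{-n-i}.\tag{4.7}$$
In particular $\|\partial_t^jK(t)\|\lesssim t^{-j}\mu(t)$ for $t\ge1$.

Split $\int t^ke^{-\lambda t}\beta K\,dt$ using the factors $1-\beta(t/\theta)$ and $\beta(t/\theta)$. The first part is $\lesssim\int_1^{2\theta}t^k\mu\,dt\lesssim M_k$. After $k+2$ integrations by parts, the second is $\lesssim\theta^{k+1}\mu(\theta)\lesssim M_k$. These two estimates use only that $\mu$ is decreasing. Thus
$$\|\mathcal R_0^{(k)}\|\lesssim M_k.$$

Since $t\mu(t)\le1$, we have $\int_1^ts^j\mu(s)\,ds\le t^j$ for $j\ge1$. Consequently $M_jM_k\le2M_{j+k}$ for $j,k\ge1$. For $n\ge3$, (4.5) and (4.6) now give
$$\|\mathcal R^{(k)}(\lambda)\|\lesssim M_k\,\ell(\theta)^{-2}\qquad(k\ge1,\ |\lambda|\le1).\tag{4.8}$$

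**Step 4: proof of (4.8) for $n=2$.** Let $\theta_*=\min(\theta,a^{-2})\ge2$. Let $J:\mathbb C^2\to Y$ be the inclusion of the constants, with transpose $J^\top:Y'\to\mathbb C^2$. Write
$$\mathcal R_0=J\Lambda J^\top+\mathcal R_1,\qquad\Lambda(\lambda)=\int\beta(t)e^{-\lambda t}\,\Gamma(0,t)\,dt.$$
For $t\ge1$, (4.7) shows that $K(t)-J\Gamma(0,t)J^\top$ obeys the bounds for $K$ with $\mu^{3/2}$ in place of $\mu$. Step 3 therefore gives
$$|\Lambda^{(k)}|\lesssim M_k,\qquad\|\mathcal R_1^{(k)}\|\lesssim1+\int_1^\theta t^k\mu^{3/2}dt.$$
On $[1,\theta_*]$ we have $\mu\approx1/t$, and beyond $\theta_*$ we have $\mu^{1/2}\le\theta_*^{-1/2}$. Hence
$$\|\mathcal R_1\|\lesssim1,\qquad\|\mathcal R_1^{(k)}\|\lesssim\theta_*^{-1/2}M_k\lesssim\ell(\theta)^{-2}M_k\quad(k\ge1).\tag{4.9}$$

The splitting in Step 3, together with $\int_{a^{-2}}^\infty\mu\le1$, shows that $\Lambda=\int_1^{\theta_*}e^{-\lambda t}\Gamma(0,t)\,dt+O(1)$. For $a=0$ one has $\Gamma(0,t)=I/(8\pi t)$. Therefore
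$$\Big|e^{-\lambda t}\Gamma(0,t)-\frac I{8\pi t}\Big|\lesssim|\lambda|+at^{-1/2},$$
and so
$$\mathcal R_0=\frac{\log\theta_*}{8\pi}JJ^\top+O(1).$$
By (4.3), $\mathcal Q\mathcal R_0$ and $\mathcal R_0\tilde{\mathcal Q}$ are bounded. Since $J$ is injective and $J^\top$ is onto, (4.5) implies
$$\|\mathcal QJ\|+\|J^\top\tilde{\mathcal Q}\|\lesssim1/\ell(\theta).\tag{4.10}$$

Now insert $\mathcal R_0=J\Lambda J^\top+\mathcal R_1$ in (4.6). A term containing $\mathcal R_1$ gains $\ell(\theta)^{-2}$ by (4.9). The remaining term begins with $\mathcal QJ$ and ends with $J^\top\tilde{\mathcal Q}$, so it gains $\ell(\theta)^{-2}$ by (4.10). This proves (4.8).

**Step 5: inversion.** By density assume $F\in C_c^\infty(\Omega)$, and normalize $\|f\|_{2n}+\|F\|_{2n}=1$. Put $v(t)=T(t)P(f+\operatorname{div}F)$ and $\varphi(z)=\langle f,z\rangle-\langle F,\nabla z\rangle$. Then $\|\varphi\|_{Y'}\lesssim1$. For $k\ge\max(j+2,n+1)$ and any $c>0$, Laplace inversion gives
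$$\partial_t^j\big(t^kv(t)\big)\big|_B=\frac{(-1)^k}{2\pi i}\int_{\operatorname{Re}\lambda=c}\lambda^je^{\lambda t}\,\mathcal R^{(k)}(\lambda)\varphi\,d\lambda.$$

For $t\ge1$ choose $c=1/t$, so that $\theta\le3t$. For $s\ge1$ we have $s^nm(s)\approx\min(s,a^{-2})^{n/2}\ell(s)^{-2}$. Thus $1\lesssim\theta^nm(\theta)\lesssim t^nm(t)$. As $s^k\mu(s)$ is increasing, (4.8) yields
$$\|\mathcal R^{(k)}(\lambda)\|\lesssim\theta^{k+1}m(\theta)\lesssim|\lambda|^{n-k-1}t^nm(t)\qquad(|\lambda|\le1).$$
So the part $|\lambda|\le1$ of the integral is $\lesssim t^km(t)$. By (4.2) the rest is $\lesssim1\lesssim t^km(t)$. Leibniz's rule now gives
$$\|\partial_t^jv(t)\|_{H^1(D\cap B)}\lesssim m(t)\qquad(t\ge1,\ j=0,1,2,\dots).$$

Each $v_j=\partial_t^jv$ solves the Stokes system with right side $-v_{j+1}-a\partial_1v_j$ and vanishes on $\partial D$. Finitely many applications of (F2) and Sobolev embedding, on shrinking balls, give the $L^\infty$ bound on $D\cap B_{4L}$. ∎

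## 5. Construction of the solution

Write $[g]_r=\|g\|_{L^r(\Omega)}+\|g\|_{L^\infty(D\setminus\Omega)}$.

**Proposition 5.1.** *Let $F\in L^\infty(\mathbb R;L^{2n}(D))$ vanish for large negative times. Suppose that $[F(t)]_{2n}\le V(t)$ and that $\mathcal I(1_{D\setminus\Omega}|F|)\le W$ on $\mathbb R^n\times\mathbb R$. Then $|\mathcal BF|\lesssim w$ on $D\times\mathbb R$.*

*Proof.* Put $F_1=1_\Omega F$ and $F_2=F-F_1$. Let
$$v_0(t)=\int_{-\infty}^t\Gamma(t-\tau)*\operatorname{div}F_2(\tau)\,d\tau$$
be the whole-space solution. Then $|v_0|\lesssim W$.

For $|x|\le2L$ and $|y|\ge3L$ we have $d(x-y,\sigma)\gtrsim1$. So (F3) and (3.4) give $\|v_0(t)\|_{C^2(B_{2L})}\lesssim V(t)$. On $B_{2L}$ we also have
$$|\mathbb P\operatorname{div}F_2(x,t)|\lesssim\int|x-y|^{-n-1}|F_2(y,t)|\,dy\lesssim V(t).$$
The equation for $v_0$ then gives $|\partial_tv_0|\lesssim V(t)$ on $B_{2L}$. Hence $f=(\partial_t-\Delta+a\partial_1)\Pi v_0$ is supported in $\overline{B_{2L}}$ and satisfies $|f|\lesssim V(t)$.

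The solenoidal field $v_0-\Pi v_0$ vanishes on $B_L$, and on $\mathbb R^n$ it solves
$$(\partial_t-\Delta+a\partial_1)(v_0-\Pi v_0)=\mathbb P\operatorname{div}F_2-f.$$
Test this with mollifications of the zero extension of $\zeta\in\mathcal D_{(2n)'}$. In the limit we obtain (2.4) with data $(-f,F_2)$. Therefore
$$\mathcal BF=v_0-\Pi v_0+\mathcal S[f,F_1].$$

Proposition 4.1, (4.1) and (3.4) now give $|\mathcal BF|\lesssim V(t)\lesssim w$ on $D\cap B_{4L}$. For $|x|\ge4L$ apply (2.7) to $\mathcal BF$, using (2.3) for $\mathcal I|F_1|$. This gives
$$|\mathcal BF(x,t)|\lesssim|x|^{-n}V(t)+W(x,t)+\int_{-\infty}^td(x,t-\tau)^{-n}V(\tau)\,d\tau.$$
Lemma 3.1(c) finishes the proof. ∎

Combine this with Lemma 3.1(a),(b), with (3.4), and with $\omega\lesssim a^{-1/4}$. For $F$ vanishing at large negative times, and for any unit interval $I\subset(-\infty,1]$, we get
$$\Big[\frac{F(t)}{w(\cdot,0)\,w(\cdot,t)}\Big]_{2n}\le1\ \text{ for all }t\quad\Longrightarrow\quad|\mathcal BF|\lesssim a^{-1}w,\tag{5.1}$$
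$$\Big[\frac{F(t)}{w(\cdot,0)}\Big]_{2n}\le1_I(t)\ \text{ for all }t\quad\Longrightarrow\quad|\mathcal BF|\lesssim a^{-1/4}w.\tag{5.2}$$

Let $\delta_hu(t)=u(t+h)-u(t)$. Let $X$ be the space of $u\in C(\mathbb R;L^{4n}(D))$ that vanish for $t\le0$ and satisfy
$$\|u\|_X=\sup_{t\in\mathbb R,\ h>0}\Big[\frac{\delta_hu(t)}{w(\cdot,t)}\Big]_{4n}<\infty.$$
Taking $t=0$ shows that $[u(h)/w(\cdot,0)]_{4n}\le\|u\|_X$. Thus $X$ is a Banach space, continuously embedded in $C_b(\mathbb R;L^{4n})$. By (3.3), every element of $X$ has a limit in $L^{4n}$ as $t\to\infty$.

**Proposition 5.2.** *We have $\|U\|_X\lesssim a\eta$. For $t\ge2$ and $h>0$ we also have $|\delta_hU(x,t)|\lesssim a\eta\,w(x,t)$ on all of $D$, and $\|U(t)\|_{L^\infty(\Omega)}\lesssim a$.*

*Proof.* **Near the body.** Let $r=4n$. By regularity for the Neumann problem, $Pb\in W^{1,r}(D)$. For $g\in L^{r'}_\sigma$ and $z=e^{-tA_{-a}}g$ we have $\langle T'(t)Pb,g\rangle=\langle Pb,(\Delta+a\partial_1)z\rangle$. Integrate by parts once and use the trace inequality. For $t<1$ this gives
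$$|\langle T'(t)Pb,g\rangle|\lesssim\|z\|_{W^{1,r'}}+\|\nabla z\|_{L^{r'}(\partial D)}\lesssim\|z\|_{W^{1,r'}}^{1/r}\|z\|_{W^{2,r'}}^{1/r'}\lesssim m(t)\|g\|_{r'}.$$

Put $Z(t)=T'(t)Pb+T(t)Pf_0$. With Proposition 4.1 we obtain $\|Z(t)\|_{L^{4n}(\Omega)}\lesssim m(t)$ for $t>0$, and $\|Z(t)\|_{L^\infty(\Omega)}\lesssim m(t)$ for $t\ge1$. An integration by parts in time removes $\psi'$ from the definition of $U$:
$$U(t)=a\psi(t)(Pb-b)+a\int_0^\infty Z(\sigma)\psi(t-\sigma)\,d\sigma.$$
Since $\delta_h\psi=0$ on $[1,\infty)$, (4.1) gives
$$\|\delta_hU(t)\|_{L^{4n}(\Omega)}\lesssim aV(t)\quad(t\in\mathbb R),\qquad\|\delta_hU(t)\|_{L^\infty(\Omega)}\lesssim\frac{aV(t)}{\ell(t)}\quad(t\ge2).\tag{5.3}$$
On $\Omega$ we have $V\lesssim a^{1/4}w\lesssim\eta w$, so these are the required bounds there.

By its original definition and Proposition 4.1, $U(t)$ converges uniformly on $\Omega$ to
$$U_\infty=-ab+a\int_0^\infty T(\sigma)Pf_0\,d\sigma,\qquad\|U_\infty\|_{L^\infty(\Omega)}\lesssim a.$$
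With (5.3), this gives the last assertion of the proposition.

**Away from the body.** Apply (2.7) to $\delta_h(U+a\psi b)$. For $|x|>3L$,
$$|\delta_hU(x,t)|\lesssim a|x|^{-n}V(t)+\int_{-\infty}^td(x,t-\tau)^{-n}s_h(\tau)\,d\tau,\tag{5.4}$$
where $s_h(\tau)=\inf_c\|\delta_hU(\tau)-c\|_{L^1(\mathcal A)}\lesssim aV(\tau)$. For $n\ge3$, Lemma 3.1(c) completes the proof.

For $n=2$ we must gain a logarithm. In the notation of Section 4,
$$b-\mathcal R(\lambda)(\lambda b+f_0)=(e_1)^\lambda|_B=e_1-\mathcal Q(\lambda)e_1.$$
Letting $\lambda\downarrow0$ gives $U_\infty+ae_1=a\lim\mathcal Q(\lambda)e_1$ in $L^2(\Omega)$. By (4.10), $\|U_\infty+ae_1\|_{L^2(\Omega)}\lesssim a\eta$. For $\tau\ge1/a$ we have $\ell(\tau)\approx|\log a|$, so (5.3) gives
$$\|U(\tau)+ae_1\|_{L^1(\Omega)}\lesssim a\eta,\qquad s_h(\tau)\lesssim a\eta V(\tau)\qquad(\tau\ge1/a).$$
For $\tau<0$ we have $\delta_hU(\tau)=U(\tau+h)$. This vanishes if $\tau+h\le0$, and we may take $c=-ae_1$ if $\tau+h\ge1/a$. Altogether,
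$$s_h\lesssim aV\cdot\big(\eta+1_{[0,1/a]}+1_{[-h,\,-h+1/a]}\big).$$
Lemma 3.1(c),(d) bound (5.4) by $Ca(\eta+a^{1/8})w\lesssim a\eta\,w$. ∎

### Proof of Theorem 1

The operator $\mathcal B$ commutes with $\delta_h$, and
$$\delta_h(u\otimes v)=\delta_hu\otimes v(\cdot+h)+u\otimes\delta_hv.$$
For $u\in X$, the function $\delta_h((1-\psi)u)$ is a difference of two terms, supported in the time intervals $[-h,1-h]$ and $[0,1]$. So (5.1) and (5.2) give, pointwise on $D\times\mathbb R$,
$$\begin{aligned}|\delta_h\mathcal B(u\otimes v)|&\lesssim a^{-1}\|u\|_X\|v\|_X\,w,\\|\delta_h\mathcal B(a(1-\psi)u\otimes e_1)|&\lesssim a^{3/4}\|u\|_X\,w.\end{aligned}\tag{5.5}$$

By Proposition 5.2, $\|U\|_X\le C_0a\eta$. On the ball $\|u\|_X\le2C_0a\eta$, the map $u\mapsto U+\mathcal BG(u)$ has Lipschitz constant $\lesssim\eta+a^{3/4}$. For $a\le a_0(D)$ it is therefore a contraction of this ball. Its fixed point is the mild solution $u$.

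Put $u_s=\lim_{t\to\infty}u(t)$. Let $h\to\infty$ in (5.5) and in Proposition 5.2. For $t\ge2$ this gives (1.5). For $t=0$, together with $\|U_\infty\|_{L^\infty(\Omega)}\lesssim a$, it gives $|u_s|\lesssim a\eta\,w(\cdot,0)$.

**The limit does not depend on $\psi$.** Let $\tilde\psi$ also satisfy (1.1). Since $\psi-\tilde\psi$ is supported in $[0,1]$, the arguments for (5.3) and (5.4) give $\sup_t[(U-\tilde U)(t)/w(\cdot,t)]_{4n}<\infty$. By (5.1), (5.2) and induction, the same holds for the difference of corresponding Picard iterates. These iterates therefore have equal limits as $t\to\infty$. They converge in $C_b(\mathbb R;L^{4n})$, so the two solutions have equal limits too.

**The limit solves (1.3).** Put $v_s=u_s+ab\in L^{2n}_\sigma$ and $\Sigma=u_s\otimes u_s\in L^2\cap L^\infty$. Integrate (2.4) for $u+a\psi b$ over $[t,t+1]$ and let $t\to\infty$. We obtain
$$\langle v_s,(1+A_{-a})\zeta\rangle=\langle v_s+af_0,\zeta\rangle+\langle\Sigma,\nabla\zeta\rangle\qquad(\zeta\in\mathcal D_{(2n)'}).$$
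Hence
$$v_s=(1+A_a)^{-1}P(v_s+af_0)-(1+A_a)^{-1}P\operatorname{div}\Sigma\in\mathcal D_{2n}+H_0.$$
So $u_s$ is a bounded $H^1_{\rm loc}(\overline D)$ weak solution of (1.3). By (F2) and iteration, $u_s\in W^{2,r}_{\rm loc}(\overline D)$ and $p_s\in W^{1,r}_{\rm loc}(\overline D)$ for all $r<\infty$. The remaining assertion $\nabla u_s\in L^2$ is part of Lemma 6.1 below. ∎

## 6. The exact rate

From now on constants may depend on $a$ and $\psi$. By (2.1), $U$ is bounded on $D\times[0,2]$. Hence, for all $t\in\mathbb R$,
$$|u-u_s|\lesssim W(x,t),\qquad|u|+|u_s|\lesssim W(x,0)\lesssim(1+|x|)^{-(n-1)/2}.\tag{6.1}$$
The upper bound in (1.6) follows from (3.3). For the lower bound we show that $u_s$ has a nontrivial wake, and that $u(t)$ does not yet have it far downstream.

Extend $u_s$ by $-ae_1$ and $p_s$ by $0$ to $\mathcal O$. Then, on $\mathbb R^n$, $u_s$ is solenoidal and
$$-\Delta u_s+a\partial_1u_s+\operatorname{div}\Sigma+\nabla p_s=\phi,\qquad\phi=(\partial_\nu u_s-p_s\nu)\,dS.\tag{6.2}$$
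Here $\phi\in H^{-1}$ is a finite measure on $\partial D$, and $\hat\phi(0)=\mathbf F$.

**Lemma 6.1.** *We have $\nabla u_s\in L^2$, $\|\nabla u_s\|_2^2=-a\mathbf F_1>0$, and*
$$\hat u_s(\xi)=\frac{\mathbb P(\xi)\big(\hat\phi(\xi)-i\hat\Sigma(\xi)\xi\big)}{|\xi|^2+ia\xi_1}.\tag{6.3}$$

*Proof.* The curl of (6.2) and the condition $\operatorname{div}u_s=0$ give (6.3) away from $\xi=0$. Let $\kappa=(|\xi|^2+|\xi_1|)^{-1/2}$, which belongs to $L^s_{\rm loc}$ for $s<n+1$. The right side of (6.3) is $\lesssim\kappa^2|\hat\phi|+\kappa|\hat\Sigma|$, so it lies in $L^1+L^2$. Its inverse transform differs from $u_s\in L^4$ by a polynomial, which must vanish. This proves (6.3). Also $|\xi||\hat u_s|\lesssim\kappa|\hat\phi|+|\hat\Sigma|\in L^2$.

By density, (6.2) may now be tested with any element of $H$. Let $\hat\varphi\in C_c^\infty$ be real, even, and equal to $1$ near $0$. Put $\varphi_\varepsilon=\varepsilon^n\varphi(\varepsilon\,\cdot)$ and test with $\zeta=u_s-\varphi_\varepsilon*u_s\in H$. By Plancherel, $\int\partial_1u_s\cdot\zeta=0$. As $\varepsilon\to0$, we have $\nabla\zeta\to\nabla u_s$ in $L^2$ and $\zeta\to u_s$ uniformly. Finally,
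$$\int\Sigma:\nabla u_s=\tfrac12\int\operatorname{div}(|u_s|^2u_s)=0,$$
by a cut-off argument, since $|u_s|^3\in L^{n/(n-1)}$. Thus $\|\nabla u_s\|_2^2=\phi(u_s)=-a\mathbf F_1$. This is positive because $u_s$ is not constant. ∎

Let $Q_R=\{R^2<x_1<2R^2,\ |x'|<R\}$. Fix a nonzero $g\in C_c^\infty(Q_1)$ with $g\ge0$, and put $g_R(x)=R^{-2}g(x_1/R^2,x'/R)$. Then
$$\hat g_R(\xi)=R^{n-1}\hat g(R^2\xi_1,R\xi'),\qquad\|g_R\|_{q'}=CR^{2\gamma_q}\quad(1\le q\le\infty).$$

**Lemma 6.2.** *$\int u_{s,1}\,g_R\,dx$ has a nonzero limit as $R\to\infty$.*

*Proof.* Use Parseval's formula and (6.3). Substitute $\xi=(\zeta_1/R^2,\zeta'/R)$, and note that then $\mathbb P(\xi)e_1\to e_1$ for almost every $\zeta$. By dominated convergence, the contribution of $\phi$ tends to
$$\frac{\mathbf F_1}{(2\pi)^n}\int\frac{\overline{\hat g(\zeta)}}{|\zeta'|^2+ia\zeta_1}\,d\zeta=\frac{\mathbf F_1}a\int\Big(\frac a{4\pi x_1}\Big)^{\frac{n-1}2}e^{-\frac{a|x'|^2}{4x_1}}g(x)\,dx\ne0.$$

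It remains to show that the contribution of $\Sigma$ tends to zero. With $u_s=(u_{s,1},u_s')$,
$$|e_1\cdot\mathbb P(\xi)\hat\Sigma\xi|\le2|\xi_1||\hat\Sigma|+|\xi'|\,\big|\widehat{u_{s,1}u_s'}\big|.$$
Let $1<r,s\le2$. By the Hölder and Hausdorff–Young inequalities, the contribution is at most a constant times
$$\|\Sigma\|_r\|\hat g_R\|_r+\|u_{s,1}u_s'\|_s\,\big\|(|\xi'|^2+|\xi_1|)^{-1/2}\hat g_R\big\|_s\lesssim\|\Sigma\|_rR^{n-1-\frac{n+1}r}+\|u_{s,1}u_s'\|_sR^{n-\frac{n+1}s}.$$
The first term tends to zero if $\max(1,q_*/2)<r<\min(2,q_*)$. For the second we need $u_{s,1}u_s'\in L^s$ for some $1<s<(n+1)/n$. This is clear for $n\ge3$, where $q_*\le2$.

For $n=2$ we have $|\mathbb P(\xi)e_2|=|\xi_1|/|\xi|$, so (6.3) gives $|\hat u_{s,2}|\lesssim|\hat\phi|/|\xi|+|\hat\Sigma|$. By Hausdorff–Young, $u_{s,2}\in L^q+L^2$ for every $q>2$. Being bounded, $u_{s,2}$ lies in $L^q$ for every $q>2$. Since $u_{s,1}\in L^q$ for every $q>3$, the product lies in $L^{4/3}$, and $4/3<3/2$. ∎

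**Lemma 6.3.** *For $t\ge2L$ and $|x|\ge4t$,*
$$|u(x,t)|\lesssim\big((t/|x|)^{1/2}+t^{-1/2}\big)|x|^{-(n-1)/2}.$$

*Proof.* Apply (2.7) to $u+a\psi b$, with $F=G(u)$. Only the times $0\le\tau\le t$ contribute. By (6.1),
$$|F(y,\tau)|\lesssim(1+|y|)^{1-n}+1_{[0,1]}(\tau)(1+|y|)^{(1-n)/2}.$$
For $|y|\le|x|/4$ we have $d(x-y,t-\tau)\ge|x|/2$. So this part of $\mathcal I|F|$, together with the other terms of (2.7), is $\lesssim t|x|^{-n}+|x|^{-(n+1)/2}$. Since $\int d(y,\sigma)^{-n-1}dy=C\sigma^{-1/2}$, the part $|y|>|x|/4$ is $\lesssim t^{1/2}|x|^{1-n}+t^{-1/2}|x|^{(1-n)/2}$. As $n\ge2$, each of these four terms obeys the stated bound. ∎

### Proof of Theorem 2

**The lower bound.** For large $t$ and $R^2\ge4t$, Lemma 6.3 gives $|\int u_1(t)\,g_R|\lesssim\sqrt t/R+t^{-1/2}$. By Lemma 6.2, there are therefore $c,C_1,t_1>0$ such that
$$\Big|\int(u_1(t)-u_{s,1})\,g_R\Big|\ge c\qquad(t\ge t_1,\ R\ge C_1\sqrt t).$$
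For such $t$ and $R$, Hölder's inequality gives
$$\|u(t)-u_s\|_{L^q(Q_R)}\gtrsim R^{-2\gamma_q}\qquad(1\le q\le\infty).$$
The choice $R=C_1\sqrt t$ completes the proof of (1.6). If $q\le q_*$, then $\gamma_q\le0$, and letting $R\to\infty$ shows that $u(t)-u_s\notin L^q$.

**The leading term.** Let $n\ge3$. Put
$$\Phi_\tau(z)=\langle u(\tau),\mathcal Cz\rangle+\langle G(u)(\tau),\nabla\Pi z\rangle,\qquad\Phi_\infty(z)=\langle u_s,\mathcal Cz\rangle-\langle\Sigma,\nabla\Pi z\rangle.$$
Then $\Phi_\tau=0$ for $\tau\le0$, and $|(\Phi_\tau-\Phi_\infty)(z)|\lesssim V(\tau)\|z\|_{C^2(B_{2L})}$ by (6.1). For a constant vector $e$, testing (6.2) with $\Pi e$ gives $\Phi_\infty(e)=\mathbf F\cdot e$. Hence, with $z_\sigma$ as in Lemma 2.1,
$$\Phi_\infty(z_\sigma)=e\cdot\Gamma(x,\sigma)\mathbf F+O\big(d(x,\sigma)^{-n-1}\big).$$

Write (2.6) for $u+a\psi b$, and subtract its limit as $t\to\infty$, which exists by dominated convergence. Let $\mathcal E(x,t)$ be the function inside the norm in (1.7). For $|x|>3L$ and $t\ge2$ we obtain
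$$\begin{aligned}|\mathcal E(x,t)|\lesssim{}&|x|^{-n}V(t)+\int_0^td(x,t-\tau)^{-n}V(\tau)\,d\tau+k_t(x)\\&+\mathcal I\big(W(\cdot,0)W\big)(x,t)+\mathcal I\big(1_{[0,1]}W(\cdot,0)\big)(x,t),\end{aligned}$$
where $k_t(x)=\int_t^\infty d(x,\sigma)^{-n-1}d\sigma$. On $\Omega$ we have $\mathcal E=O(t^{1-n})$ directly. We estimate the five terms in $L^q(\{|x|>3L\})$. Below, $\varepsilon>0$ is arbitrarily small.

1. The first term is $O(t^{1-n})$.

2. Split the second at $\tau=t/2$. By (3.5), the part $\tau>t/2$ is $\lesssim t^{1-n}W(x,0)$. Since $V$ is integrable on $(0,\infty)$, the other part has norm $O(t^{-\frac n2(1-\frac1q)})$.

3. By (3.2) and (3.5), $k_t\lesssim(\rho+\sqrt t)^{-n}$ for $t\ge1$. So (3.3) gives $\|k_t\|_q=O(t^{-\gamma_q-1/2})$.

4. The fourth term is at most
$$k_{t/2}*W(\cdot,0)^2+k_0*\big(W(\cdot,0)W(\cdot,t/2)\big).$$
Since $W(\cdot,0)^2\in L^r$ for all $r>1$, Young's inequality bounds the first convolution by $O(t^{-\gamma_q-1/2+\varepsilon})$. By (3.4), $W(\cdot,0)W(\cdot,t/2)\lesssim(\rho+\sqrt t)^{2-2n}$. By (3.5), $k_0\in L^s$ for $\frac{n+1}n<s<\frac n{n-1}$. With $s$ near $\frac{n+1}n$, Young's inequality and (3.3) bound the second convolution by $O(t^{-\gamma_q-(n-2)/2+\varepsilon})$.

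5. For the last term use Young's inequality and $W(\cdot,0)\in L^r$, with $r$ slightly larger than $q_*$. This gives $O(t^{-\frac12-\frac n{n+1}\gamma_q+\varepsilon})$.

Since $n\ge3$ and $\gamma_q\le\frac{n-1}2$, each bound is $o(t^{-\gamma_q})$. This proves (1.7). ∎
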